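\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Span}{Span}

\title{The singularity probability of random integer matrices\\ with entries of any size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate the probability that an $n\times n$ matrix with independent entries uniform in $\{-m,\ldots,m\}$ is singular, assuming no relation between $n$ and $m$. We show that it equals $(2n^2+O(n^{1.1}+\log m))(2m+1)^{-n}$. We also treat arbitrary independent real entries that take each value with probability at most $p$, where $p$ is bounded away from $1$. Here we prove the bound $p^{cn}$ conjectured by Karingula and Lovett, with the optimal constant $c=1-o(1)$. For $p\ge\exp(-n^{1/30})$ we prove the sharper bound $(1+o(1))n^2p^{n-1}$, which sign matrices attain.
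\end{abstract}

\section{Introduction}

Consider an $n\times n$ matrix with independent entries uniform in $\{-m,\ldots,m\}$. With probability about $2n^2(2m+1)^{-n}$, two of its rows or two of its columns agree up to sign, and then it is singular. Karingula and Lovett \cite{KL} bounded the singularity probability by $m^{-cn}$ for a small absolute constant $c>0$. We show that the simple lower bound is very close to the truth for all $n$ and $m$.

\begin{theorem}[Integer entries]\label{main}
Let $n,m\ge1$, and let $M$ be an $n\times n$ matrix with independent entries uniform in $\{-m,\ldots,m\}$. Then, with an absolute implied constant,
$$
\Pr[M\text{ is singular}]=\frac{2n^2+O(n^{1.1}+\log m)}{(2m+1)^n}.
$$
\end{theorem}

This is an asymptotic formula whenever $n\to\infty$ and $\log m=o(n^2)$. The term $\log m$ cannot be removed, since for fixed $n\ge2$ the probability has order $m^{-n}\log m$ \cite{Kat}.

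Karingula and Lovett also conjectured a bound of $p^{cn}$ for any entry distribution whose atoms have mass at most $p$, and suggested that the entries need not be identically distributed. Our second theorem addresses this setting. Logarithms written $\log$ are in base $2$.

\begin{theorem}[General entries]\label{general}
Let $0<p<1$, and let $M$ be an $n\times n$ matrix with independent real entries, each taking any given value with probability at most $p$.
\begin{enumerate}
\item[(a)] If $\exp(-n^{1/30})\le p\le p_0<1$, then for some $C$ depending only on $p_0$,
$$\Pr[M\text{ is singular}]\le (n^2+Cn^{1.1})\,p^{n-1}.$$
\item[(b)] For all $n$ and $p$, and some absolute constant $C$,
$$\Pr[M\text{ is singular}]\le \big(n\log(2/p)\big)^{Cn}p^{n-1}.$$
\end{enumerate}
\end{theorem}

At $p=1/2$, uniform sign matrices attain the leading term in (a). The exponent $n-1$ in (b) is optimal for every $n\ge2$: if the entries are uniform in $\{2,4,\ldots,2^L\}$, then the first two rows are proportional with probability at least $2^{-n-1}L^{1-n}$.

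\begin{corollary}[The Karingula--Lovett conjecture]\label{conj}
Let $M$ be as in Theorem~\ref{general}, with $p\le p_0<1$. There are $c,C>0$, depending only on $p_0$, such that
$$
\Pr[M\text{ is singular}]\le \min\big(p^{\,n-Cn^{0.97}},\ p^{cn}\big).
$$
\end{corollary}

Some restriction on $p$ is necessary. If each entry is $0$ with probability $p=1-1/n$ and $1$ otherwise, then a zero row appears with probability $1-o(1)$, whereas $p^{cn}\to e^{-c}$.

\subsection{Connections to coding theory}

A $k\times n$ matrix is \emph{MDS} if all its $k\times k$ minors are nonzero. It is shown in \cite{KL} that integer MDS matrices exist over an alphabet of size $(Cn/k)^C$, and that size $\sqrt{n/k}$ is necessary for $k\ge2$. Their union bound, combined with Corollary~\ref{conj}, lowers the exponent to $1+o(1)$ as $k\to\infty$, and works for every real alphabet.

\begin{corollary}
There is an absolute constant $C$ such that, for $n\ge k$, every finite $A\subset\R$ with $|A|^{1-Ck^{-0.03}}>en/k$ contains the entries of some $k\times n$ MDS matrix.
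\end{corollary}

\begin{proof}
Choose the entries independently and uniformly from $A$. The expected number of vanishing minors is at most $(en/k)^k|A|^{-k+Ck^{0.97}}<1$.
\end{proof}

\subsection{Related works}

For sign matrices, Koml\'os \cite{Kom} showed that the singularity probability tends to zero, and Kahn, Koml\'os and Szemer\'edi \cite{KKS} showed that it is exponentially small. After improvements in \cite{TV,BVW}, Tikhomirov \cite{Tik} obtained the rate $(1/2+o(1))^n$. Jain, Sah and Sawhney \cite{JSS} found the asymptotics for every fixed finitely supported law that is not uniform on its support. Recently Hu, Song and Wu \cite{HSW} settled the uniform case. Their work is the closest to ours, and it contains Theorem~\ref{main} for each fixed $m$. It also bounds the least singular value, which we do not. The constants in these results depend on the entry distribution.

For entries with different laws and fixed $p$, Bourgain, Vu and Wood \cite{BVW} proved the bound $(\sqrt p+o(1))^n$ when all values come from a set of bounded size. Polavarapu \cite{Pol} proved an exponential bound under the atom condition alone, with a rate depending on $p$. When both $n$ and $m$ grow, the bounds we know of have the form $m^{-cn}$ \cite{KL,VWW}.

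For fixed $n\ge2$, Katznelson \cite{Kat} proved that the number of singular integer matrices of Euclidean norm at most $T$ is asymptotic to $c_nT^{n^2-n}\log T$. For entries from an arbitrary finite set $A\subset\R$, Shkredov and Shparlinski \cite{SS} bounded the number of matrices with a given determinant by $O(|A|^{15/2})$ for $n=3$, and by $O_n(|A|^{n^2-2+2/n})$ for $n\ge4$. For determinant zero, Theorem~\ref{general}(b) gives the optimal exponent $n^2-n+1$, up to logarithmic factors.

\subsection{Proof techniques}

We start from the exchange argument of \cite{KKS}. It shows that a subspace $V$ is unlikely to be the row span if some auxiliary random vectors fall in $V$ much more often than the rows do. In \cite{KKS,TV,BVW} these vectors are lazy versions of the rows, analyzed by Fourier methods. We instead sample one point of $V$ and search for others near it, using the order of the real line. Subspaces that are too light for this method are handled by the Szemer\'edi--Trotter theorem \cite{ST}.

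Several other ideas are borrowed. Cutting a product set into cells is standard in incidence geometry, see \cite{SdZ,SS}. Sorting vectors by scale imitates the successive minima of a lattice. Passing to a densest restriction is familiar from work on sunflowers \cite{ALWZ}. Projecting to a plane in order to count incidences follows Elekes and T\'oth \cite{ET}. We also use the halfspace containers of Braverman, Kol, Moran and Saxena \cite{BKMS}.

\subsection{Directions for further research}

\paragraph{Very small atoms.} We do not prove the bound of Theorem~\ref{general}(a) when $p<\exp(-n^{1/30})$. Is the singularity probability $O(n^2p^{n-1})$ for all $p\le1/2$?

\paragraph{Very large entries.} We do not determine how the coefficient of $\log m$ in Theorem~\ref{main} depends on $n$. Doing so should give an asymptotic formula for all $m$.

\paragraph{Paper outline.} Section~\ref{sec:approach} sets up the exchange argument, and Section~\ref{sec:prelim} collects the tools. Sections~\ref{sec:small} and~\ref{sec:moderate} bound the contribution of heavy subspaces, for small and for moderate $p$. Section~\ref{sec:light} treats light subspaces. The theorems are deduced in Section~\ref{sec:complete}.

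\section{General approach}\label{sec:approach}

\paragraph{Notation.} The letters $c,C$ denote positive constants that may change from line to line. Whenever we assume $p\le p_0$, constants and the meaning of ``$n$ is large'' may depend on $p_0$. For $B\subset[n]$ we write $x_B$ for the restriction of a vector and $\mu_B$ for the marginal of a measure. A \emph{box} is a product of intervals.

A \emph{$p$-matrix} has independent, finitely supported real entries whose atoms have mass at most $p$. Until the end of Section~\ref{sec:moderate}, $M$ is an $N\times n$ $p$-matrix with $n\ge2$ and $N\in\{n,n+1\}$. Its rows are $X_1,\ldots,X_N$, their laws are $\mu^{(1)},\ldots,\mu^{(N)}$, and their span is $V(M)$. The \emph{weight} of a proper subspace $V\subset\R^n$ is
$$\rho(V)=\max_i\mu^{(i)}(V)\le p.$$
We only consider subspaces of positive weight. A proper subspace $V$ is \emph{nontrivial} if every nonzero vector of $V^\perp$ has at least three nonzero coordinates.

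\paragraph{Guessing a subspace.} The following definition isolates what the exchange argument needs.

\begin{definition}
A random subspace $U\subset\R^n$ \emph{guesses $V$ with gain $\Gamma$} if, for some integer $u\ge0$,
$$\Pr[U\subset V,\ \dim U=u]\ge\Gamma\rho(V)^{u+1}.$$
\end{definition}

\begin{lemma}[Exchange, after \cite{KKS}]\label{exchange}
Let $\mathcal V$ be a family of proper subspaces. If a single random subspace $U$ guesses every member of $\mathcal V$ with gain $\Gamma$, then
$$\Pr[V(M)\in\mathcal V]\le 2^Np^{N-n}/\Gamma.$$
\end{lemma}

\begin{proof}
Take $U$ independent of $M$. Fix $V\in\mathcal V$ and the corresponding $u$. Suppose that $U\subset V=V(M)$ and $\dim U=u$. Then some set $J$ of $\dim V-u$ rows spans $V$ together with $U$. The remaining rows lie in $V$, and there are at least $u+1+N-n$ of them. Hence
$$
\Gamma\rho(V)^{u+1}\Pr[V(M)=V]\le \rho(V)^{u+1}p^{N-n}\sum_{J\subset[N]}\Pr\big[U+\Span(X_i:i\in J)=V\big].
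$$
Cancel $\rho(V)^{u+1}$ and sum over $V$. Each $J$ contributes at most $1$.
\end{proof}

In our constructions $U$ is also sampled with some discrete parameters chosen uniformly at random. The right parameters depend on $V$, and we pay for them by dividing by the number of choices.

\section{Preliminary estimates}\label{sec:prelim}

\paragraph{Affine subspaces and product measures.} The first claim is Odlyzko's bound \cite{Odl}. It holds because on a subspace of codimension $r$, some $r$ coordinates are determined by the others.

\begin{claim}\label{odl}
If the factors of a product measure have atoms of mass at most $p$, then every affine subspace of codimension $r$ has mass at most $p^r$.
\end{claim}

\begin{claim}\label{mixture}
Let $L$ be a positive integer. A law on $\R$ with atoms of mass at most $1/L$ is a mixture of uniform laws on $L$-element sets.
\end{claim}

\begin{proof}
Let $F^{-1}$ be the quantile function and let $t$ be uniform in $(0,1)$. Use the points $F^{-1}((i+t)/L)$ for $0\le i<L$. They are distinct, since the preimage of a value is a half-open interval of length at most $1/L$.
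\end{proof}

\begin{claim}\label{crossing}
Let $\mu$ be a finitely supported product measure on $\R^n$. Split the support of each factor into consecutive blocks of mass at most $1/L$, with $L$ an integer, and call a product of blocks a cell. The cells meeting a given affine subspace $W$ of codimension $r$ have total mass at most $(n/L)^r$.
\end{claim}

\begin{proof}
Apply Claim~\ref{mixture} to the block containing each coordinate. We may thus assume that each coordinate has exactly $L$ blocks, all equally likely. Separate them by $L-1$ parallel hyperplanes per coordinate. With $d=n-r$, these hyperplanes cut $W$ into at most $\sum_{i\le d}\binom ni(L-1)^i$ regions. This follows by induction, since each hyperplane of the last family adds at most as many regions as the other $n-1$ families cut on a flat of dimension $d-1$. Dividing by $L^n$ gives $\Pr[\mathrm{Bin}(n,1/L)\ge r]\le(n/L)^r$.
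\end{proof}

\paragraph{Anti-concentration.} For $0<\eta<1/2$, the \emph{$\eta$-core} of a real random variable $\xi$ is the interval $[a^-,a^+]$, where $a^-$ is least with $\Pr[\xi\le a^-]\ge\eta$ and $a^+$ is largest with $\Pr[\xi\ge a^+]\ge\eta$. Each of the events $\xi<a^-$ and $\xi>a^+$ has probability at most $\eta$. So the core has positive length if all atoms have mass less than $1-2\eta$. We use the Kolmogorov--Rogozin inequality \cite{Rog} in the following form.

\begin{claim}\label{KR}
Let $\xi_1,\ldots,\xi_s$ be independent, with $\eta$-cores of length at least $\sigma>0$. Their sum lies in any given interval of length $\sigma$ with probability $O(1/\sqrt{\eta s})$.
\end{claim}

\begin{claim}\label{three}
Let $\xi_1,\xi_2,\xi_3$ be independent and finitely supported, with atoms of mass at most $p\le p_0$. Then $\Pr[\xi_1+\xi_2+\xi_3=t]\le(1-c)p$ for all $t$.
\end{claim}

\begin{proof}
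Put $\eta=(1-p_0)/3$ and $c=\eta^2/10$, and suppose that the bound fails. Condition on the sum being $t$. The conditional law of each pair is at most $1/(1-c)$ times its original law, so the two are within total variation distance $c$.

Let $[a_i^-,a_i^+]$ and $[b_i^-,b_i^+]$ be the $(\eta/2)$-core and the $\eta$-core of $\xi_i$. Take distinct $i,j,k$, and let $\pi=\Pr[\xi_i\ge a_i^+]\ge\eta/2$. Conditionally, the event $\{\xi_i\ge a_i^+,\xi_j\ge b_j^+\}$ has probability at least $\pi\eta-c$. The event $\{\xi_i\ge a_i^+,\xi_k<a_k^-\}$ has probability at most $\pi\eta/2+c$, which is smaller. Therefore $a_i^++b_j^++a_k^-\le t$. Symmetrically, $a_i^-+b_j^-+a_k^+\ge t$. Subtract, and add over the three cyclic orders. This gives $\sum_j(b_j^+-b_j^-)\le0$, although each $\eta$-core has positive length.
\end{proof}

\paragraph{Partners.} We will need to move a coordinate to a different but nearby value.

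\begin{claim}\label{partner}
Let $\xi$ have a finitely supported law $\mu$ with atoms of mass at most $p\le p_0$. It can be coupled with a \emph{partner} $\xi'\ne\xi$, whose law is at most $\mu/(1-p_0)$, so that each $t\in\R$ lies weakly between $\xi$ and $\xi'$ with probability at most $3p$.
\end{claim}

\begin{proof}
If $p\ge1/3$, draw $\xi'$ from $\mu$ conditioned on differing from $\xi$. Otherwise let $s$ be uniform in $(0,1)$, and take $\xi=F^{-1}(s)$ and $\xi'=F^{-1}(s+p\bmod 1)$. These are distinct. For $t$ to lie between them, either $s>1-p$, or $F(t-)-p\le s\le F(t)$. These events have probability at most $p$ and $2p$.
\end{proof}

\paragraph{Containers.} A \emph{slab} with normal $v$ is a set $\{y:\ip{v,y}\in I\}$, with $I$ a closed interval.

\begin{claim}\label{containers}
Let $\mu$ be a finitely supported probability measure on $\R^d$ with rational masses, and let $0<\theta<1/2$. There is a family of $(d/\theta)^{O(d)}$ sets with the following property. For every slab $S$, some member $\Sigma$ contains $S\cap\operatorname{supp}\mu$ and has $\mu(\Sigma)\le\mu(S)+2\theta$.
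\end{claim}

\begin{proof}
Theorem 2.6 of \cite{BKMS} states that every finite $P\subset\R^d$ has $(d/\theta)^{O(d)}$ subsets such that, for each halfspace $H$, one of them contains $H\cap P$ and at most $\theta|P|$ further points. To apply it, realize each trace of a halfspace on $\operatorname{supp}\mu$ by a halfspace whose boundary avoids the support. Replace each atom by a cluster of points, proportional in number to its mass, which none of these halfspaces splits. In each container keep the atoms whose entire cluster is present. Finally, a slab is an intersection of two halfspaces, so we take pairwise intersections.
\end{proof}

\section{Small atoms}\label{sec:small}

Set $Z=12n\lceil\log(2/p)\rceil^2$ and $K=Z^9$. Call a proper subspace $V$ \emph{locally degenerate} if the following holds for every row law $\mu$. In any box with sides $I_j$ satisfying $\mu_j(I_j)\le2/K$, the points of $V\cap\operatorname{supp}\mu$ lie in an affine subspace of dimension at most $n-2$. The goal of this section is the following lemma.

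\begin{lemma}\label{small}
There is a random subspace that guesses every proper subspace with gain $K^{-Cn}p^{1-n}$, and every locally degenerate subspace $V$ with gain $K^{-Cn}\rho(V)p^{2-2n}$.
\end{lemma}

Write $\rho=\rho(V)$, and let $r=1$ in the first case and $r=2$ in the second. The required gain is then $K^{-Cn}\rho^{r-1}p^{-r(n-1)}$. With probability $1/2$ we output $\{0\}$, which has gain $1/(2\rho)$. This suffices if $\rho\le4p^n$ or $p>1/(2K)$, so assume that neither holds. Let $h\ge1$ be the largest integer with $K^{-h}\ge2p$. Let $\mu$ be a row law with $\mu(V)=\rho$, and let $\nu=\mu(\cdot\,|V)$.

\paragraph{Cells.} Let $F_j$ be the distribution function of $\mu_j$. For $0\le\ell\le h$, group the values $a$ in its support into blocks according to $\lceil K^\ell F_j(a)\rceil$. These partitions are nested, and each block at level $\ell$ has mass between $K^{-\ell}/2$ and $3K^{-\ell}/2$. Products of blocks are the \emph{cells} at level $\ell$, and $Q_\ell(x)$ denotes the one containing $x$.

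Put $\eps=1/(4h)$. For a cell $Q$ meeting $V$, fix an affine subspace $W(Q)$ of least dimension with $\nu(W(Q)\,|\,Q)\ge1-\eps$. For $x\in\operatorname{supp}\nu$ define
$$
d_\ell=\dim W(Q_\ell(x)),\qquad \gamma_\ell=\log_K\frac{\mu(V\,|\,Q_\ell(x))}{\rho}.
$$
Thus $\gamma_0=0$, $K^{\gamma_h}\le1/\rho$, $d_0\le n-1$, and $d_\ell\le n-r$ for $\ell\ge1$. We call $x$ \emph{typical} if $x\neq0$ and
\begin{equation}\label{typical}
\gamma_t-\gamma_\ell\ge(n-d_\ell)(t-\ell-1/9)\qquad\text{for all }0\le\ell<t\le h.
\end{equation}

\begin{claim}\label{manytypical}
The typical points have $\nu$-mass at least $1/4$.
\end{claim}

\begin{proof}
The origin has mass at most $p^n/\rho\le1/4$. The points with $x\notin W(Q_\ell(x))$ for some $\ell<h$ have mass at most $h\eps=1/4$.

Now fix $\ell<t$ and a cell $Q$ at level $\ell$, with $W(Q)$ of codimension $a\ge1$. Apply Claim~\ref{crossing} to $\mu(\cdot\,|Q)$ with $L=K^{t-\ell}/3$. The subcells at level $t$ that meet $W(Q)$ carry at most a fraction $(3nK^{\ell-t})^a$ of $\mu(Q)$. In those that violate \eqref{typical}, the density of $V$ is less than $(K^{t-\ell}/Z)^a\mu(V|Q)$. So they carry at most a fraction $(3n/Z)^a\le1/(4h^2)$ of $\nu(Q)$. Sum over $Q$ and over the at most $h^2$ pairs $(\ell,t)$.
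\end{proof}

For typical $x$, put $D_\ell=\max_{t\ge\ell}d_t$ and $s=\max(D_0,1)-1$. For $1\le j\le s$, let $\ell_j$ be the largest level with $d_{\ell_j}>j$.

\begin{claim}\label{sumgain}
For typical $x$ we have $\sum_{j=1}^s\gamma_{\ell_j}+r\gamma_h\ge r(n-1)h-6n$.
\end{claim}

\begin{proof}
Put $a_\ell=n-D_\ell$ and $b_\ell=\max(D_{\ell+1},1)$. Exactly $b_\ell-1$ of the levels $\ell_j$ exceed $\ell$, so the left side equals
$$\sum_{\ell=0}^{h-1}(b_\ell+r-1)(\gamma_{\ell+1}-\gamma_\ell).$$
Discard the term $\ell=0$, which is nonnegative by \eqref{typical}. Split the other indices into maximal intervals on which $(a_\ell,b_\ell)$ has a constant value $(a,b)$. Here $a\ge r$, and by \eqref{typical} an interval of length $t$ contributes at least $a(b+r-1)(t-1/9)$. We use the identity
$$a(b+r-1)=r(a+b-1)+(a-r)(b-1).$$

If $a>r$ and $b>1$, then $r(a+b-1)\le8(a-r)(b-1)$, since $r\le2$. As $t-1/9\ge8t/9$, the contribution is at least $r(a+b-1)t$. Otherwise $a(b+r-1)=r(a+b-1)\le2n$, and the contribution is at least $r(a+b-1)t-2n/9$. Since $D_\ell$ is nonincreasing, at most two intervals have $a=r$ and at most three have $b=1$.

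Finally, $a_\ell+b_\ell-1\ge n-1-(D_\ell-D_{\ell+1})$, and the differences telescope. The total is at least $r((n-1)(h-1)-n)-2n\ge r(n-1)h-6n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{small}]
Choose uniformly a row law $\mu$, an integer $0\le s\le n-2$, and levels $\ell_1,\ldots,\ell_s$. Sample $x\sim\mu$, and then independently $y_j\sim\mu(\cdot\,|Q_{\ell_j}(x))$. Output $U=\Span(x,y_1,\ldots,y_s)$.

By Claim~\ref{manytypical}, some value of $s$ belongs to typical points of $\mu$-mass at least $\rho/(4n)$. For each such $x$, the correct parameters are chosen with probability $K^{-O(n)}$. The span of $x,y_1,\ldots,y_{j-1}$ has dimension at most $j<d_{\ell_j}$. By the minimality of $W(Q_{\ell_j}(x))$, the point $y_j$ lies in $V$ and outside this span with probability at least $\eps\rho K^{\gamma_{\ell_j}}$. By Claim~\ref{sumgain} and $K^{-\gamma_h}\ge\rho$,
$$
\Pr[U\subset V,\ \dim U=s+1]\ge K^{-O(n)}\rho^{s+1}\rho^rK^{r(n-1)h}.
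$$
Since $K^h>1/(2pK)$, this is the required gain.
\end{proof}

\section{Moderate atoms}\label{sec:moderate}

When $p$ is not extremely small, we can avoid the loss of $K^{Cn}$.

\begin{lemma}\label{moderate}
Let $p\le p_0$ and let $n$ be large. Suppose that all atoms of the entries have masses that are multiples of $1/R$, where $R$ is an integer with $\ln R\le n^{1/25}$. Then
$$
\Pr\big[V(M)\text{ is nontrivial and }\rho(V(M))>p^{2n/3}\big]\le e^{-cn}p^N.
$$
\end{lemma}

Throughout the section we use the parameters
$$
\alpha=n^{-1/20},\qquad w=\lceil\alpha n\rceil,\qquad \kappa=n^{-2/3},\qquad\Lambda=n^{1/5},\qquad\theta=p\alpha^3.
$$
Since $1/R\le p\le p_0$, we have
\begin{equation}\label{params}
w\ln(nR)=o(n),\qquad p^w\le R^{-2},\qquad n\ln R=o(\Lambda w),\qquad e^\Lambda p^{\kappa w}\le1/4.
\end{equation}
We first show that a subspace of large codimension becomes much denser inside some box.

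\begin{claim}\label{increment}
Let $\mu$ be a row law, let $B\subset[n]$, and let $W\subset\R^B$ be an affine subspace of codimension at least $2w$. Some box $Q$ satisfies $\mu_B(Q)\ge p^{2w}$ and $\mu_B(W|Q)\ge p^{-\kappa w}\mu_B(W)$.
\end{claim}

\begin{proof}
Assume $\mu_B(W)>0$. Among the boxes of mass at least $p^{2w}$, choose $Q$ to maximize $\mu_B(W|Q)\mu_B(Q)^\kappa$. The maximum is at least $\mu_B(W)$, so we are done if $\mu_B(Q)<p^w$. Suppose instead that $\mu_B(Q)\ge p^w$.

Let $\lambda=\mu_B(\cdot\,|Q)$ and $\nu=\lambda(\cdot\,|W)$. Obtain a box $Q'$ from $Q$ by shrinking at most two sides. If it has positive mass, then its mass is at least $p^wR^{-2}\ge p^{2w}$. So maximality gives
\begin{equation}\label{maximal}
\nu(Q')\le\lambda(Q')^{1-\kappa}.
\end{equation}
Let $J$ be the set of coordinates that are not constant under $\lambda$. Each other coordinate contributes a factor at most $p$ to $\mu_B(Q)$, so $|J|\ge|B|-w$. For $j\in J$, let $z_j$ be the $j$th coordinate, shifted and scaled to have mean $0$ and variance $1$ under $\lambda$.

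The condition $z_j^2\le t$ defines an interval. By \eqref{maximal} and $(1-s)^{1-\kappa}\le1-(1-\kappa)s$, we get $\nu(z_j^2>t)\ge(1-\kappa)\lambda(z_j^2>t)$. Integrating gives $\E_\nu z_j^2\ge1-\kappa$. Applied to single values, \eqref{maximal} shows that for distinct $i,j\in J$ the measure
$$\zeta=R^{2\kappa}\lambda_{\{i,j\}}-\nu_{\{i,j\}}$$
is nonnegative. Put $\tau=R^{2\kappa}-1+\kappa=O(\kappa\ln R)$. Both $z_i^2$ and $z_j^2$ have $\zeta$-integral at most $\tau$. By Cauchy--Schwarz, $|\E_\nu z_iz_j|=|\int z_iz_j\,d\zeta|\le\tau$. Likewise $\E_\nu z_j^2\le R^{2\kappa}$.

So the matrix $G=(\E_\nu z_iz_j)_{i,j\in J}$ differs from the identity by at most $\tau$ in each entry. Each zero eigenvalue of $G$ contributes $1$ to the squared Frobenius norm of $G-I$. Hence the nullity of $G$ is at most $n^2\tau^2=O(n^{3/4})$. On the other hand, $\nu$ is supported on $W$, so $G$ has rank at most $|B|-2w+1$ and nullity at least $w-1$. This is a contradiction.
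\end{proof}

Now fix a proper subspace $V$ of weight $\rho=p^k$, with $k<2n/3$. Fix a row law $\mu$ with $\mu(V)=\rho$, and let $\nu=\mu(\cdot\,|V)$. For $B\subset[n]$ and $z\in\R^{[n]\setminus B}$, define the slice
$$V_z=\{y\in\R^B:(y,z)\in V\}.$$
We regard $\R^B$ as a subspace of $\R^n$.

\begin{definition}
We call $V$ \emph{clustered} if there are $B$ with $|B|\ge k+3w$, a slice $V_z$, and a box $Q\subset\R^B$ such that $\mu_B(Q)\ge p^{2w}$ and $\mu_B(V_z|Q)\ge e^\Lambda\rho$.
\end{definition}

\begin{claim}\label{clustered}
One random subspace guesses every clustered $V$ with gain $(4/p)^n$.
\end{claim}

\begin{proof}
Choose $\mu$, $B$ and $Q$ uniformly from the at most $N2^nR^{2n}$ possibilities. Sample $y_0,\ldots,y_w$ independently from $\mu_B(\cdot\,|Q)$, and output the span of their differences. Suppose that the parameters are correct. By Claim~\ref{odl}, an affine subspace of $\R^B$ of dimension less than $w$ has mass at most $p^{k+2w}\le\rho\mu_B(Q)$. So the $y_i$ are affinely independent points of $V_z$ with probability at least $((e^\Lambda-1)\rho)^{w+1}$. In this case the output lies in $V$ and has dimension $w$. The gain is at least $(e^\Lambda-1)^{w+1}/(N2^nR^{2n})$, which suffices by \eqref{params}.
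\end{proof}

Suppose from now on that $V$ is not clustered, and that some $v\in V^\perp$ has more than $w$ nonzero coordinates. Whenever $|B|\ge k+3w$, we have
\begin{equation}\label{spread}
\mu_B(V_z)\le e^\Lambda\rho,\qquad\text{and}\qquad \mu_B(W)\le\rho/4
\end{equation}
for every affine $W\subset V_z$ of codimension at least $2w$ in $\R^B$. The second bound follows from Claim~\ref{increment} and \eqref{params}.

Given a point $x$ and a set $T\subset[n]$, draw a partner $x_j'$ of $x_j$ for each $j\in T$, using the coupling of Claim~\ref{partner} for $\mu_j$. Let $x^j\in\R^T$ be $x_T$ with $x_j$ replaced by $x_j'$.

\begin{claim}\label{slab}
There is a set $T$ with $n-k-4w\le|T|\le n-k-3w$ such that, for $B=[n]\setminus T$ and $x\sim\nu$, the following all hold with probability at least $1/4$.
\begin{enumerate}
\item[(i)] $x_T\ne0$ and $\mu_B(V_{x_T})\ge\rho/2$.
\item[(ii)] There is a slab $S\subset\R^B$ with normal $v_B$ and $\mu_B(S)\le2\theta$ such that all but at most $w$ indices $j\in T$ satisfy $V_{x^j}\subset S$ and $\mu_B(V_{x^j})\ge\alpha^2\rho$.
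\end{enumerate}
\end{claim}

\begin{proof}
Put $\eta=\alpha^4$. Let $\sigma_j$ be $|v_j|$ times the length of the $\eta$-core of $\mu_j$. Let $H$ consist of the $w$ indices with the largest $\sigma_j$, and let $\sigma=\min_{j\in H}\sigma_j>0$.

\emph{Choosing $T$.} Let $t_0=\lfloor n-k-3w\rfloor$. For $T\subset[n]\setminus H$ with $|T|\le t_0$, the density of $\nu_T$ with respect to $\mu_T$ is $g(z)=\mu_{[n]\setminus T}(V_z)/\rho$. It is at most $e^\Lambda$ by \eqref{spread}. So the relative entropy $D(T)=D(\nu_T\|\mu_T)$, in natural units, lies in $[0,\Lambda]$. Average $D(T)$ over the sets of each size. At one of the $w$ steps from size $t_0-w$ to size $t_0$, the average increases by at most $\Lambda/w$. Hence some $T$ of the stated size satisfies
$$\frac1{|T|}\sum_{j\in T}\big(D(T)-D(T\setminus\{j\})\big)\le\Lambda/w.$$
By the chain rule the $j$th term is $D(\nu_T\|\pi_j)$, where $\pi_j=\nu_{T\setminus\{j\}}\times\mu_j$. Let $\eps_j$ be the total variation distance between $\nu_T$ and $\pi_j$. By Pinsker's inequality, the average of the $\eps_j$ is at most $\sqrt{\Lambda/w}\le\alpha^2$.

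We have $\nu_T(g<1/2)\le1/2$ and $\nu_T(\{0\})\le e^\Lambda p^{|T|}=o(1)$. So (i) holds with probability at least $1/2-o(1)$. It remains to show that (ii) holds with probability $1-o(1)$.

\emph{Anti-concentration on $B$.} Let $\psi$ be the law of $\ip{v_B,y}$ for $y\sim\mu_B$. Since $H\subset B$, Claim~\ref{KR} shows that $\psi$ gives mass at most $\alpha^5$ to each interval of length $\sigma$, because $1/\sqrt{\eta w}=O(\alpha^{7.5})$. The same bound holds if we omit from the sum an index $i\in H$ with $\sigma_i=\sigma$. Splitting according to whether $y_i$ lies in its core, we see that every atom of $\psi$ has mass at most $p\alpha^5+2\eta p\le\theta$.

\emph{Good indices.} Let $I_j$ be the closed interval between $-\ip{v_T,x_T}$ and $-\ip{v_T,x^j}$. Call $j$ \emph{good} if $g(x^j)\ge\alpha^2$ and $\psi(I_j)\le\theta$. This depends only on $x_T$ and $x_j'$. At a cost of $\eps_j$ in probability, we may therefore assume $x_T\sim\pi_j$.

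The law of $x^j$ is then at most $\pi_j/(1-p_0)$. As $\pi_j(g<\alpha^2)\le\alpha^2+\eps_j$, the first condition fails with probability $O(\alpha^2+\eps_j)$. The second condition always holds if $v_j=0$. Otherwise, fix $x_{T\setminus\{j\}}$. Outside an event of probability $O(\eta)$, both $x_j$ and $x_j'$ lie in the core of $\mu_j$. When they do, $I_j$ lies in a fixed interval of length $\sigma_j\le\sigma$. Each point of that interval belongs to $I_j$ with probability at most $3p$. So the expectation of $\psi(I_j)$, restricted to this case, is at most $3p\alpha^5$. By Markov's inequality, the second condition fails with probability $O(\alpha^2)$.

The expected number of indices that are not good is thus $O(\alpha^2n)=o(w)$, and there are at most $w$ of them with probability $1-o(1)$. The intervals $I_j$ share an endpoint, so the union $I$ of the good ones is an interval with $\psi(I)\le2\theta$. The slab $S=\{y:\ip{v_B,y}\in I\}$ contains $V_{x^j}$ for every good $j$.
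\end{proof}

\begin{claim}\label{unclustered}
One random subspace guesses with gain $(4/p)^n$ every $V$ of weight greater than $p^{2n/3}$ that is not clustered and has a normal vector with more than $w$ nonzero coordinates.
\end{claim}

\begin{proof}
Choose uniformly a row law $\mu$ and sets $J\subset T\subset[n]$, and put $B=[n]\setminus T$. Then proceed as follows, returning $\{0\}$ if a step is undefined.
\begin{enumerate}
\item Sample $x\sim\mu$ and the partners $x_j'$ for $j\in T$.
\item Sample $y_1,\ldots,y_{|B|-2w}\sim\mu_B$ independently. Let $U_0$ be the span of the vectors $y_a-x_B$.
\item Apply Claim~\ref{containers} to the image of $\mu_B$ in $\R^B/U_0$. Choose a container uniformly, and let $\Sigma\subset\R^B$ be its preimage.
\item For $j\in J$, sample $y^j\sim\mu_B(\cdot\,|\Sigma)$ independently. Output the span $U$ of $U_0$, $x$, and the vectors $(y^j,x^j)-x$ for $j\in J$.
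\end{enumerate}
Given the correct $\mu$ and $T$, with probability at least $\rho/4$ we have $x\in V$ and the conclusions of Claim~\ref{slab}. Then there is a set $J$ of $|T|-w-1$ indices satisfying (ii), with $x_{T\setminus J}\ne0$. The correct $\mu,T,J$ are chosen with probability at least $1/(N3^n)$.

By (i) and \eqref{spread}, each $y_a$ lies in $V_{x_T}$, and outside the affine span of $x_B$ and the earlier points, with probability at least $\rho/4$. If this happens for all $a$, then $U_0\subset V$ and $\R^B/U_0$ has dimension $2w$. Moreover $v_B\perp U_0$, so $S$ is the preimage of a slab in this quotient. With probability $(2w/\theta)^{-O(w)}=e^{-o(n)}$, the set $\Sigma$ contains $S\cap\operatorname{supp}\mu_B$ and has mass at most $4\theta$. Then each $y^j$ lies in $V_{x^j}$ with probability at least $\alpha^2\rho/(4\theta)=\rho/(4p\alpha)$.

When all this happens, $U\subset V$. Looking at the coordinates in $T$ shows that $x$ and the vectors $(y^j,x^j)-x$ are linearly independent modulo $U_0$. So $U$ has dimension $u=1+|B|-2w+|J|=n-3w$. The probability of success is at least
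$$e^{-O(n)}\rho^u(p\alpha)^{-|J|}.$$
Since $\rho=p^k$ and $|J|\ge n-k-5w-1\ge n/4$, the gain is at least $e^{-O(n)}p^{-n}n^{n/80}$. This exceeds $(4/p)^n$ for large $n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{moderate}]
By Lemma~\ref{exchange}, the subspaces in Claims~\ref{clustered} and~\ref{unclustered} contribute at most $2^{2-n}p^N$. In the remaining case, $M$ has a minimal dependent set of $s$ columns, with $3\le s\le w$. Some $s-1$ rows determine the relation among these columns, and all its coefficients are nonzero. By Claim~\ref{three}, each other row satisfies the relation with probability at most $(1-c)p$. So this case has probability at most
$$\sum_{s=3}^w(nN)^s\big((1-c)p\big)^{N-s+1}\le(1-c)^Np^Ne^{o(n)}.\qedhere$$
\end{proof}

\section{Light subspaces}\label{sec:light}

In this section $M$ is an $n\times n$ $p$-matrix. For $i\in\{n-2,n-1,n\}$, let $X_i'$ be an independent copy of $X_i$. Let $M_i$ be the $n\times(n-1)$ $p$-matrix with columns $X_1,\ldots,X_{n-3},X_i,X_i'$. The weight of a row span always refers to the row laws of its own matrix.

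\begin{lemma}\label{light}
Let $p\le p_0$, let $n$ be large, and let $\delta\ge p^n$. Suppose that for each $i\in\{n-2,n-1,n\}$:
\begin{enumerate}
\item[(1)] $\Pr[X_i,X_i'\text{ are nonzero and proportional}\,]\le\delta$;
\item[(2)] $\Pr[V(M_i)\text{ is nontrivial and has weight greater than }p^{2(n-1)/3}]\le p^n$.
\end{enumerate}
Let $p^n\le\rho_0\le p^{2n/3}$. The probability that $M$ is singular, and that both $V(M)$ and $V(M^{\mathsf T})$ have weight at most $\rho_0$, is $O\big(\delta(1+\ln(\rho_0/p^n))\big)$.
\end{lemma}

The Szemer\'edi--Trotter theorem \cite{ST} states that $P$ points and $L$ lines in the real projective plane have $O(P^{2/3}L^{2/3}+P+L)$ incidences. We need a weighted consequence.

\begin{claim}\label{triples}
Let $\omega$ be a finitely supported measure of total mass at most $1$ on the real projective plane. Let $a=\sum_x\omega(x)^2$ and $0<t_0\le\rho_0$. The triples of distinct points that lie on a line of mass at most $\rho_0$ have $\omega^3$-measure
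$$O\big(t_0+a\ln(\rho_0/t_0)+\rho_0^2\big).$$
\end{claim}

\begin{proof}
For distinct $x,y$, let $\phi(x,y)$ be the total mass of the points $z$ on the line $xy$ with $\omega(z)\le\min(\omega(x),\omega(y))$. Set $\phi(x,y)=0$ if that line has mass greater than $\rho_0$, or if $x=y$. The measure in question is at most $3\int\phi\,d\omega^2$. It therefore suffices to prove
\begin{equation}\label{tail}
\omega^2(\phi\ge t)=O(a/t+\rho_0)\qquad\text{for }t_0\le t\le\rho_0.
\end{equation}
Let $\omega'$ be the restriction of $\omega$ to the points of mass at most $c_0t$, for a small absolute constant $c_0$. The other points have total mass at most $a/(c_0t)$, so we may discard the pairs involving them. For any remaining pair with $\phi(x,y)\ge t$, the line $xy$ has $\omega'$-mass in $[t,\rho_0]$.

For $s\ge t$, let $L$ be the number of lines of $\omega'$-mass at least $s$. It is finite, since each such line contains two support points. Let $P_\tau$ be the number of points of $\omega'$-mass greater than $\tau$. Then $P_\tau\le\min(1/\tau,a/\tau^2)$, so $\int_0^\infty P_\tau^{2/3}d\tau\le6a^{1/3}$. Integrating the incidence bound over $0<\tau<c_0t$ gives
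$$sL\le C\big(6a^{1/3}L^{2/3}+1+c_0tL\big).$$
For $c_0\le1/(2C)$ we get $L=O(a/s^3+1/s)$. Hence the pairs spanning a line of $\omega'$-mass in $[s,2s)$ have measure at most $4s^2L=O(a/s+s)$. Summing over $s=2^jt\le\rho_0$ proves \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{light}]
First suppose that some $n-1$ rows are dependent. We claim that $V(M^{\mathsf T})$ is then determined by $n-2$ columns. If $M$ has rank at most $n-2$, it is their span. Otherwise the unique relation among the rows omits some row $i$. Deleting that row leaves a matrix of rank $n-2$, and $n-2$ columns of this matrix determine the relation, whose orthogonal complement is $V(M^{\mathsf T})$. In both cases the two other columns lie in $V(M^{\mathsf T})$. So these cases contribute $O(n^3\rho_0^2)=O(p^n)$.

Now suppose that every $n-1$ rows are independent. Condition on $Y=\Span(X_1,\ldots,X_{n-3})$, which has dimension $n-3$. In the projective plane of $\R^n/Y$, the last three rows give distinct points on the line $V(M)/Y$. For $i\in\{n-2,n-1,n\}$, let $\omega_i$ be the image in this plane of $\mu^{(i)}$ restricted to $\R^n\setminus Y$. Let $\omega$ be the average of the three measures. Their product is at most $27\omega^3$, and the line has $\omega$-mass at most $\rho_0$. By Claim~\ref{triples} with $t_0=p^n$, the conditional probability is
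$$O\Big(p^n+\ln(\rho_0/p^n)\sum_i\sum_x\omega_i(x)^2\Big).$$

The sum $\sum_x\omega_i(x)^2$ is the conditional probability that $X_i$ and $X_i'$ are nonzero and proportional modulo $Y$. On this event the columns of $M_i$ satisfy exactly one relation up to scaling, and it involves both $X_i$ and $X_i'$. Either it involves nothing else, or $V(M_i)$ is nontrivial. The first event has probability at most $\delta$. In the second, two rows of $M_i$ lie in the span of the others. By (2), it has probability at most $p^n+n^2p^{4(n-1)/3}\le2p^n$. Averaging over $X_1,\ldots,X_{n-3}$ completes the proof.
\end{proof}

\section{Completing the proof}\label{sec:complete}

Let $\T$ be the event that some two rows or some two columns of the square matrix $M$ are linearly dependent. If $M$ is singular and $\T$ fails, then both $V(M)$ and $V(M^{\mathsf T})$ are nontrivial. Let $\beta$ bound the probability, for each of $M$ and $M^{\mathsf T}$, that the row span is nontrivial and has weight greater than $\rho_0$. Under the hypotheses of Lemma~\ref{light},
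\begin{equation}\label{master}
\Pr[M\text{ is singular}]\le\Pr[\T]+2\beta+O\big(\delta(1+\ln(\rho_0/p^n))\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{general}]
For (b), we may assume $n\ge2$ and $p\le1/2$, as the bound is otherwise trivial. By Claim~\ref{mixture}, $M$ is a mixture of $p'$-matrices with $p'=1/\lfloor1/p\rfloor\le2p$. Now apply Lemmas~\ref{small} and~\ref{exchange}.

For (a), we may assume that $n$ is large, since for bounded $n$ the quantity $p^{n-1}$ is bounded below. Let $R=\lceil(n/p)^7\rceil$. Generate each entry by drawing $R$ independent samples from its law and choosing one of them uniformly. The Dvoretzky--Kiefer--Wolfowitz inequality \cite{Mas} says that the empirical distribution function is uniformly within $t$ of the true one, except with probability $2e^{-2Rt^2}$. Take $t=p/(2n^2)$. Outside an event of probability at most $p^n$, all the empirical laws have atoms of mass at most $p(1+n^{-2})$. Replacing $p$ by this value changes $p^{n-1}$ by a factor $1+O(1/n)$.

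We may therefore assume that $M$ is a $p$-matrix whose masses are multiples of $1/R$, with $\ln R\le(n-1)^{1/25}$. Lemma~\ref{moderate} applies to $M$, $M^{\mathsf T}$ and each $M_i$. It gives hypothesis (2) of Lemma~\ref{light}, and allows $\rho_0=p^{2n/3}$ and $\beta=p^n$. By Claim~\ref{odl} we can take $\delta=p^{n-1}$, and
$$\Pr[\T]\le2np^n+n(n-1)p^{n-1}.$$
Since $\ln(\rho_0/p^n)\le n^{31/30}$, the result follows from \eqref{master}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{conj}]
For $p\ge\exp(-n^{1/30})$, part (a) gives the bound $p^{n-O(\log 2n)}$. For smaller $p$, part (b) gives $p^{n-O(n^{29/30}\log 2n)}$. This proves the first bound, and also the second for large $n$. For bounded $n$, expose the rows one at a time. Each avoids the span of the earlier ones with probability at least $1-p$. So the singularity probability is at most $1-(1-p)^n$, which is at most $p^{cn}$ on $(0,p_0]$ for small enough $c$.
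\end{proof}

For integer entries, write $q=2m+1$ and $p=1/q$. When $m$ is very large we replace Lemma~\ref{moderate} by the following claim.

\begin{claim}\label{lattice}
Let $n$ be large, let $\ln q>n^{1/30}$, and let $d\in\{n-1,n\}$. Let $M'$ be an $n\times d$ matrix with independent entries uniform in $\{-m,\ldots,m\}$. There is $\rho_d\in[p^d,p^{2d/3}]$, with $\ln(\rho_d/p^d)=O(n\log n+\log q)$, such that
$$
\Pr\big[V(M')\text{ is nontrivial and has weight greater than }\rho_d\big]\le p^n(\log q)^{d-n+1}.
$$
\end{claim}

\begin{proof}
Let $K$ and $C$ be as in Lemma~\ref{small}, in dimension $d$, and put $\rho_d=4^dK^{Cd}p^{d-2}$. We have $\log K=O(\log n+\log\log q)=o(\log q)$ and $n\log\log q=O(n\log n+\log q)$. So $\rho_d$ has the stated size. By Lemmas~\ref{small} and~\ref{exchange}, the locally degenerate subspaces of weight greater than $\rho_d$ contribute at most $2^n4^{-d}p^n=o(p^n)$.

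Any other proper subspace $V$ is a hyperplane with a basis of integer vectors whose coordinates are at most $2q/K$ in absolute value. Let $v$ be a primitive integer normal. By Hadamard's inequality $\|v\|_2\le(dq)^d$, and if $V$ is nontrivial then $\|v\|_2\ge\sqrt3$.

The lattice $V\cap\Z^d$ has covolume $\|v\|_2$, and it has a fundamental domain inside the parallelepiped spanned by this basis. The translates of this domain by the lattice points in $[-m,m]^d$ are disjoint, and they lie in a centered cube of side $q(1+4d/K)$. By Ball's theorem \cite{Ball}, a central hyperplane section of the unit cube has volume at most $\sqrt2$. Hence
$$
\rho(V)\le\frac{\sqrt2\,(1+4d/K)^{d-1}}{q\|v\|_2}\le\frac{3p}{2\|v\|_2}.
$$
As $\Pr[V(M')=V]\le\rho(V)^n$, it remains to bound the sum of $(3/(2\|v\|_2))^n$ over these $v$.

At most $(2n+1)^{\sqrt n}$ integer vectors have norm at most $n^{1/4}$, and they contribute $e^{o(n)}(\sqrt3/2)^n=o(1)$. For $s\ge n^{1/4}$, comparison with the volume of a ball shows that at most $(Csn^{-1/4})^d$ integer vectors have norm at most $2s$. So the vectors with norm in $[s,2s]$ contribute at most $(C'n^{-1/4})^ds^{d-n}$. For $d=n-1$, the sum over dyadic $s$ is $o(1)$. For $d=n$ there are $O(n\log(nq))$ dyadic ranges, and the sum is $o(\log q)$.
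\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The case $n=1$ is immediate. For bounded $n\ge2$, Katznelson's theorem \cite{Kat} gives a singularity probability of $O(q^{-n}\log q)$, as required. So let $n$ be large.

We first estimate $\Pr[\T]$. Two nonzero proportional rows satisfy $aX=bX'$ for coprime nonzero integers $a,b$ with $H=\max(|a|,|b|)\le m$. For given $a,b$, each coordinate satisfies this equation with probability
$$(2\lfloor m/H\rfloor+1)/q^2\le3p/(2H).$$
There are $O(H)$ pairs $(a,b)$ for each $H$, so those with $H\ge2$ contribute $O((3/4)^np^n)$. In particular, we can take $\delta=O(p^n)$ in Lemma~\ref{light}.

There are $2n(n-1)$ events asserting that two given rows, or two given columns, are equal or opposite. Each has probability $p^n$. Any two of them impose at least $2n-1$ independent linear equations, and so occur together with probability at most $p^{2n-1}$. Zero rows and columns contribute at most $2np^n$. By the Bonferroni inequalities,
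$$\Pr[\T]=(2n^2+O(n))\,p^n.$$
This proves the lower bound.

If $\ln q\le n^{1/30}$, apply Lemma~\ref{moderate} with $R=q$ and $p_0=1/3$. As before, it gives hypothesis (2) and allows $\rho_0=p^{2n/3}$ and $\beta=p^n$. The error terms in \eqref{master} are then $O(n\log q)\,p^n=O(n^{1.1})\,p^n$.

If $\ln q>n^{1/30}$, apply Claim~\ref{lattice}. The case $d=n-1$ gives hypothesis (2), and the case $d=n$ allows $\rho_0=\rho_n$ and $\beta=p^n\log q$. The error terms in \eqref{master} are then $O(n\log n+\log q)\,p^n$. In both ranges the upper bound follows.
\end{proof}

\end{document}
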